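# Benjamini–Schramm convergence with a uniform power saving

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a symmetric space of noncompact type. We show that in every irreducible congruence arithmetic quotient of $X$ of volume $V$, the points of injectivity radius at most $\beta\log V$ occupy volume at most $V^{1-\alpha}$. The constants $\alpha,\beta>0$ depend only on $X$. This proves a conjecture of Frączyk, Hurtado and Raimbault. The same bound holds for all lattices in a higher rank simple Lie group not of type $A_r$, $D_4$ or $E_6$. For the cocompact lattices in these families we deduce limit multiplicity formulas with a power saving, without assuming uniform discreteness.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with trivial centre and no compact factors. Let $X=G/K$ carry the Killing metric. For a lattice $\Gamma<G$ put $M=\Gamma\backslash X$ and $V=\operatorname{vol}M$. Let $M_{\le R}$ be the set of points of injectivity radius at most $R$, including the singular points. We allow $\Gamma$ to have torsion and to be non-uniform.

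An irreducible arithmetic lattice $\Gamma$ comes with a number field $k$, its trace field, and an absolutely simple adjoint $k$-group $\mathbf G$. The group $G$ is the product of the noncompact groups $\mathbf G(k_v)^\circ$, $v\mid\infty$, and $\Gamma$ is an arithmetic subgroup of $\mathbf G(k)$. We write $d=[k:\mathbb Q]$.

Let $\theta:\tilde{\mathbf G}\to\mathbf G$ be the simply connected cover, and let $\tilde\Gamma$ be the preimage of $\Gamma$ in $\tilde{\mathbf G}(k)$. By strong approximation, the closure $\mathcal K$ of $\tilde\Gamma$ in $\tilde{\mathbf G}(\mathbb A_f)$ is compact and open. Put
$$\Gamma^c=\tilde{\mathbf G}(k)\cap\mathcal K,\qquad \iota(\Gamma)=[\Gamma^c:\tilde\Gamma].$$
We call $\Gamma$ a *congruence lattice* if $\iota(\Gamma)=1$. This includes the lattices that are congruence with respect to either $\mathbf G$ or $\tilde{\mathbf G}$.

### Previous results

Abért, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet [7S] proved three results that concern us.

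- If $G$ has higher rank and property (T), then $\operatorname{vol}(M_{\le R})/V\to0$ along any sequence of pairwise non-conjugate irreducible lattices (Theorem 1.5).
- For uniformly discrete sequences, this Benjamini–Schramm convergence implies spectral convergence (Theorem 1.2).
- For congruence subgroups of one fixed cocompact lattice there is a power saving, with constants depending on that lattice (Theorems 1.9 and 1.12; see also [FL]).

The first two results come with no rate. When the commensurability class varies, the best results I know of are the following.

- Frączyk [Fr] obtained a power saving for torsion-free congruence lattices in $\mathrm{PGL}_2(\mathbb R)$ and $\mathrm{PGL}_2(\mathbb C)$, for radii of order $d$.
- Frączyk, Hurtado and Raimbault [FHR1] proved that $\operatorname{vol}(M_{\le\eta d})\le e^{-cd}V$ for all $G$.
- In [FHR2] they proved Benjamini–Schramm convergence for all congruence lattices, by an argument that is not effective when $d$ is bounded. They also proved $b_j(\Gamma)=\beta_j^{(2)}(X)V+O(V/d)$ for cocompact arithmetic lattices.
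- Gekhtman, Machado, Solan and Yifrach [GMSY] proved that $\operatorname{vol}(M_{\le R})/V=O((\log^*V)^{-1/8})$ for fixed $R$ and all lattices in a higher rank simple group.

Conjecture 1.1 of [FHR2] asserts that there are $\alpha,\beta>0$, depending only on $G$, such that every congruence lattice satisfies
$$\operatorname{vol}\big(M_{\le\beta\log V}\big)\le V^{1-\alpha}.\tag{1}$$
Irreducibility is necessary here and is always understood.

### New results

**Theorem A.** *There is $\delta=\delta(G)>0$ such that for every irreducible arithmetic lattice $\Gamma<G$ and every $R\ge0$,*
$$\frac{\operatorname{vol}(M_{\le R})}{V}\le e^{2R+1}\left(\frac{e^{d}\,V}{\iota(\Gamma)}\right)^{-\delta}.$$

**Theorem B.** *There are $\alpha,\beta>0$, depending only on $G$, such that (1) holds for an irreducible lattice $\Gamma<G$ in each of the following cases:*

1. *$\Gamma$ is a congruence lattice;*
2. *$G$ has real rank at least two and $\Gamma$ is non-uniform;*
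3. *$G$ is simple of real rank at least two and not of absolute type $A_r$, $D_4$ or $E_6$, and $\Gamma$ is arbitrary.*

Case 1 is the conjecture. Case 3 covers, for example, every lattice in $\mathrm{PSp}_{2g}(\mathbb R)$ with $g\ge2$, and replaces the rate of [GMSY] by a power of $V$.

The form of (1) is optimal. Balls in $X$ grow exponentially, so the injectivity radius is $O(\log V)$ everywhere. Also, subgroups of a fixed lattice that contain a fixed nontrivial element have thin parts of volume bounded below.

For cocompact $\Gamma$ let $m(\pi,\Gamma)$ be the multiplicity of $\pi\in\widehat G$ in $L^2(\Gamma\backslash G)$. For $\phi\in C_c^\infty(G)$ put
$$\nu_\Gamma(\widehat\phi)=\frac1{\operatorname{vol}(\Gamma\backslash G)}\sum_\pi m(\pi,\Gamma)\operatorname{tr}\pi(\phi).$$
The Plancherel measure satisfies $\nu^G(\widehat\phi)=\phi(1)$. Let $B_R$ be the set of elements of $G$ that move the base point of $X$ by at most $R$.

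**Theorem C.** *Let $\Gamma$ be a cocompact lattice as in case 1 or 3 of Theorem B. The following hold with positive constants independent of $\Gamma$.*

*(a) If $\phi$ is supported in $B_R$, then $|\nu_\Gamma(\widehat\phi)-\nu^G(\widehat\phi)|\le Ce^{CR}V^{-\delta}\|\phi\|_\infty$.*

*(b) If $\pi$ is non-tempered or in the discrete series, then*
$$m(\pi,\Gamma)=\nu^G(\{\pi\})\operatorname{vol}(\Gamma\backslash G)+O_\pi\big(V^{1-\alpha(\pi)}\big).$$

*(c) Let $\ell_0=\operatorname{rk}_{\mathbb C}G-\operatorname{rk}_{\mathbb C}K$. If $\ell_0=0$ or $|2j-\dim X|>\ell_0$, then $b_j(\Gamma)=\beta_j^{(2)}(X)V+O(V^{1-\alpha})$.*

We state spectral convergence for test functions and do not use Sauvageot's density principle, whose proof has a reported gap (see [FHR2]). For the cocompact higher rank lattices not covered by Theorem B, Theorem A reduces (1) to a bound on the congruence kernel. I do not prove (1) for them.

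### Method

Suppose the thin part has relative volume $\varepsilon$. In §2 we find a point at which the elements of displacement $T\approx\log(1/\varepsilon)$ are exponentially numerous and generate a Zariski dense group. In §§3–4 we show that one such point forces $V/\iota(\Gamma)\le e^{CT}$. The main difficulty is to lose only $C^d$, rather than $d^d$, when the degree is unbounded. For this we use the reverse Minkowski method of Regev and Stephens-Davidowitz, together with the Klartag–Lehec solution of the slicing problem.

Throughout, $c$ and $C$ denote positive constants that depend only on $G$ and may change from line to line.

## 2. An effective Borel density theorem

Let $\Gamma$ be an irreducible arithmetic lattice. Each nontrivial element of $\Gamma$ is nontrivial in every simple factor of $G$. For $x\in X$ put
$$\Gamma_x(t)=\{\gamma\in\Gamma:\operatorname{dist}(x,\gamma x)\le t\}.$$
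Then $\Gamma_x(t)\Gamma_x(t')\subset\Gamma_x(t+t')$. Moreover $\Gamma_x(t)\subset\Gamma_y(t+2s)$ whenever $\operatorname{dist}(x,y)\le s$.

We view $G$ inside $\operatorname{End}(\operatorname{Lie}G)$. A subset of $G$ is *full* if it generates the same $\mathbb R$-algebra as $G$. Let $\mathbb P$ be the normalized volume on $M$.

The next lemma uses functions of the kind introduced by Eskin and Margulis [EM]. The idea of comparing displacement at two scales comes from [FHR1].

**Lemma 2.1.** *Let $E$ be a finite-dimensional real representation of $G$ with no nonzero fixed vector. There is $c=c(E)>0$ with the following property. For each line $\ell\subset E$ and each $s\ge0$ there is a diffeomorphism $\Phi_{\ell,s}$ of $X$ that moves points by at most $s$ and has Jacobian at least $e^{cs}$. These maps satisfy $\Phi_{g\ell,s}=g\Phi_{\ell,s}g^{-1}$.*

*Proof.* Let $\operatorname{Lie}G=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Choose a $K$-invariant inner product on $E$ for which $\mathfrak p$ acts by symmetric operators. For $w\ne0$ put $f_w(gK)=\log\|g^{-1}w\|$. Then $f_{gw}(gx)=f_w(x)$, and $\nabla f_w$ depends only on the line $\mathbb Rw$.

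Let $\|w\|=1$ and let $(Y_i)$ be an orthonormal basis of $\mathfrak p$. At the base point, the derivative of $f_w$ along $Y_i$ is $-\langle Y_iw,w\rangle$, and
$$\operatorname{div}\nabla f_w=2\sum_i\big(\|Y_iw\|^2-\langle Y_iw,w\rangle^2\big).$$
The sum vanishes only if $w$ is a common eigenvector of $\mathfrak p$. Since $\mathfrak p$ generates the semisimple algebra $\operatorname{Lie}G$, such a vector would be fixed by $G$.

By compactness of the unit sphere and equivariance, there are $c_1,c_2>0$ with $\operatorname{div}\nabla f_w\ge c_1$ and $|\nabla f_w|\le c_2$ everywhere on $X$, for every $w\neq 0$. Take for $\Phi_{\mathbb Rw,s}$ the time-$s$ flow of $\nabla f_w/c_2$. ∎

**Proposition 2.2.** *For $T\ge r\ge0$ and $Q\ge1$,*

*(a) $\mathbb P\big(\Gamma_x(r)\ne\{1\}\text{ and }|\Gamma_x(T)|\le Q\big)\le Qe^{-c(T-r)}$;*

*(b) $\mathbb P\big(\Gamma_x(r)\ne\{1\}\text{ and }\Gamma_x(T)\text{ is not full}\big)\le Ce^{-c(T-r)}$.*

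*Proof.* The group $\Gamma$ acts freely outside a null subset of $X$. An injective equivariant map sends a fundamental domain to a fundamental domain for its image. So if such a map expands measure by $e^{cs}$, it also expands the measure of the quotient by $e^{cs}$.

(a) Let $G$ act on $\operatorname{End}(\operatorname{Lie}G)$ by conjugation, and let $E$ be the invariant complement of the fixed vectors. An element $\gamma\ne1$ is not central, so its component in $E$ spans a line $\ell_\gamma$.

Give $X\times(\Gamma\setminus\{1\})$ the product of volume and counting measure, and let $\Gamma$ act on the second factor by conjugation. Put $s=(T-r)/4$ and
$$\Omega=\{(x,\gamma):1\ne\gamma\in\Gamma_x(r),\ |\Gamma_x(T)|\le Q\}.$$
The map $\Psi(x,\gamma)=(\Phi_{\ell_\gamma,s}x,\gamma)$ is injective and equivariant, and it expands measure by $e^{cs}$.

If $(y,\gamma)=\Psi(x,\gamma)$ with $(x,\gamma)\in\Omega$, then $\gamma\in\Gamma_y(r+2s)\subset\Gamma_x(T)$. Hence $\Psi\Omega$ has at most $Q$ points above each $y\in X$, and $\Gamma\backslash\Psi\Omega$ has measure at most $QV$. So $\Gamma\backslash\Omega$ has measure at most $Qe^{-cs}V$, which proves (a).

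(b) Put $D=(\dim G)^2$, $s=(T-r)/(4D)$ and $t_i=r+4si$ for $0\le i\le D$. Let $W_x(t)$ be the real linear span of $\Gamma_x(t)$. Its dimension lies between $1$ and $D$. So for each $x$ there is $i<D$ with $W_x(t_i)=W_x(t_{i+1})$.

Suppose this space is invariant under conjugation by $G$, and that $1\neq\gamma\in\Gamma_x(r)$. Then it contains all conjugates of $\gamma^{\pm1}$. These generate $G$, since $G$ is a product of abstractly simple groups and $\gamma$ is nontrivial in each of them. So $\Gamma_x(T)$ is full.

It therefore suffices to bound, for each $i$, the probability of
$$\Omega_i=\{x:W_x(t_i)=W_x(t_{i+1}),\text{ and this space is not $G$-invariant}\}.$$
Now let $E$ be the invariant complement of the fixed vectors in the exterior algebra of $\operatorname{End}(\operatorname{Lie}G)$. The Plücker line of a non-invariant subspace $W$ projects onto a line $\ell_W\subset E$. For $x\in\Omega_i$ put $\Psi(x)=\Phi_{\ell_W,s}x$, where $W=W_x(t_i)$.

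If $y=\Psi(x)$, then $W_x(t_i)\subset W_y(t_i+2s)\subset W_x(t_{i+1})$. Thus $y$ determines $W$, and hence $x$. So $\Psi$ is injective and equivariant. It expands measure by $e^{cs}$ on each of the countably many pieces on which $W$ is constant. Hence $\mathbb P(\Omega_i)\le e^{-cs}$. ∎

**Corollary 2.3.** *There is $\eta=\eta(G)>0$ with the following property. If $\varepsilon=\mathbb P(\Gamma_x(r)\ne\{1\})>0$, then there are $x\in X$ and $1\le T\le C(1+r+\log(1/\varepsilon))$ such that*
$$\Gamma_x(T)\text{ is full},\qquad |\Gamma_x(t)|\ge e^{\eta t}\ \text{ for all }t\ge T.\tag{$*$}$$

*Proof.* Let $T\ge\max(r,1)$ be an integer. Apply (b) at $T$, and apply (a) at every integer $t\ge T$ with $Q=e^{ct/2}$. The exceptional sets have total probability at most $Ce^{cr-cT/2}$. This is less than $\varepsilon$ for some $T$ in the stated range. Take a point $x$ outside these sets with $\Gamma_x(r)\neq\{1\}$, and put $\eta=c/4$. ∎

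## 3. Many small algebraic integers force a small discriminant

In this section lattices are Euclidean, and $\det\Lambda$ is the covolume of $\Lambda$ in its span, with $\det0=1$. The quotient by a primitive sublattice $\Lambda'$ is normed by orthogonal projection, so that $\det\Lambda=\det\Lambda'\cdot\det(\Lambda/\Lambda')$. Only finitely many sublattices have determinant below a given bound. A lattice is *stable* if it has determinant $1$ and all its sublattices have determinant at least $1$.

We use the theorem of Klartag and Lehec [KL]: there is an absolute constant $C_{\rm sl}$ such that every centred convex body $\mathcal V\subset\mathbb R^d$ of volume one with scalar inertia matrix satisfies $\int_{\mathcal V}|y|^2dy\le C_{\rm sl}d$. The next lemma follows from this by the argument of Regev and Stephens-Davidowitz [RS, §6.1], which we include.

**Lemma 3.1.** *There is an absolute constant $C_0$ with the following property. If all sublattices of a lattice $\Lambda$ of rank $d$ have determinant at least $1$, then $\Lambda$ has at most $C_0^d$ points of norm at most $\sqrt d$.*

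*Proof.* We may assume that $\Lambda$ is stable, by decreasing the norm. Indeed, scale the norm down until some nonzero sublattice $\Lambda'$ has determinant exactly $1$. It is primitive, and all sublattices of $\Lambda/\Lambda'$ have determinant at least $1$. By induction we can decrease the norm on the orthogonal complement of $\Lambda'$ so that $\Lambda/\Lambda'$ becomes stable. Then $\Lambda$ is stable, because the determinant of a sublattice is at least the product of the determinants of its intersection with $\Lambda'$ and its image in $\Lambda/\Lambda'$.

Let $I(\Lambda)$ be the mean squared distance to $\Lambda$. We claim that $I(\Lambda)\le C_{\rm sl}d$ for stable $\Lambda$, and argue by induction on $d$. Stable lattices form a compact set by Mahler's criterion, so we may assume that $\Lambda$ maximizes $I$.

Suppose a sublattice $\Lambda'$ of rank strictly between $0$ and $d$ has determinant $1$. Then $\Lambda'$ and $\Lambda/\Lambda'$ are stable. The product of their Voronoi cells is a fundamental domain for $\Lambda$, so $I(\Lambda)\le I(\Lambda')+I(\Lambda/\Lambda')\le C_{\rm sl}d$.

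Otherwise $\Lambda$ is a local maximum of $I$ among all lattices of determinant $1$. As a function of the quadratic form $q$,
$$I=\int_{\mathbb R^d/\Lambda}\min_{z\in\Lambda}q(y-z)\,dy.$$
The minimizer is unique for almost every $y$. So the derivative of $I$ in the direction of a quadratic form $h$ is $\int_{\mathcal V}h$, where $\mathcal V$ is the Voronoi cell. This vanishes for all traceless $h$. Hence $\mathcal V$ has scalar inertia matrix, and the claim follows from [KL].

By Markov's inequality, at least half of the Voronoi cell of a stable lattice lies within distance $\sqrt{2C_{\rm sl}d}$ of $0$. Translate this part by the lattice points of norm at most $\sqrt d$. The translates are disjoint up to null sets and lie in a ball of radius $O(\sqrt d)$. Such a ball has volume $e^{O(d)}$. ∎

**Proposition 3.2.** *Let $k$ be a number field of degree $d$. For each embedding $\sigma:k\to\mathbb C$ let $r_\sigma=r_{\bar\sigma}\ge3$, and put $H=\prod_\sigma r_\sigma$. Let $A\subset\mathcal O_k$ generate the field $k$ and satisfy $|\sigma a|\le r_\sigma$ for all $a\in A$ and all $\sigma$. If $\epsilon>0$ and $|A|>\max(H^\epsilon,C_0^d)$, then*
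$$|\operatorname{disc}\mathbb Z[A]|\le H^{C(\epsilon)},$$
*where $C(\epsilon)$ depends only on $\epsilon$.*

*Proof.* We may assume that $1\in A$. Let $U$ be the $\mathbb Q$-span of $A$, and let $U^m$ be the span of the $m$-fold products of its elements.

*The space $U$ is large.* A nonzero algebraic integer has field norm at least $1$ in absolute value. So the points of $A$ are $H^{-1/d}$-separated in the unit ball of the norm $\max_\sigma|\sigma y|/r_\sigma$. By packing,
$$|A|\le(1+2H^{1/d})^{\dim U}\le H^{2\dim U/d}.$$
Therefore $\dim U\ge\epsilon d/2$.

*A bounded power of $U$ equals $k$.* We use the ratio set argument from sum-product theory (compare [BKT]). Let $W$ be any $\mathbb Q$-subspace of $k$ containing $U$. We claim that $W^2=k$ or $\dim W^3\ge2\dim W$. Put
$$Q=\{y/z:y,z\in W,\ z\ne0\}.$$

If $Q\ne k$, then $Q$ is not closed under both addition and multiplication. So some $y/z$ with $y,z\in W^2\setminus\{0\}$ lies outside $Q$. Then $yW\cap zW=0$, which gives $\dim W^3\ge2\dim W$.

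If $Q=k$, then division is a dominant rational map from the projective space $\mathbb P(W\oplus W)$ to affine $d$-space. So $2\dim W>d$. No $\xi\neq0$ can then make $\xi W$ orthogonal to $W$ under the trace form, and hence $W^2=k$.

Applying the claim to $U,U^3,U^9,\dots$ gives $U^m=k$, with $m$ bounded in terms of $\epsilon$.

*The discriminant is small.* This step uses the functoriality of the Harder–Narasimhan filtration of Euclidean lattices, which we spell out. Let $Z=\mathbb Z[A]$, and define Euclidean norms on $k\otimes\mathbb R$ by
$$|y|_j^2=\sum_\sigma|\sigma y|^2r_\sigma^{-2j}.$$
Elements of $A$ satisfy $|a|_1\le\sqrt d$. By Lemma 3.1, a sublattice $\Lambda_0$ of $(Z,|\cdot|_1)$ of minimal determinant has determinant less than $1$. In particular $\Lambda_0\neq0$. By minimality, every quotient of $\Lambda_0$ by a primitive sublattice has determinant at most $1$.

Among the sublattices of $(Z,|\cdot|_{m+1})$ of minimal determinant, let $\Lambda_1$ have maximal rank. It is primitive, it has determinant at most $1$, and every nonzero sublattice of $Z/\Lambda_1$ has determinant greater than $1$.

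Let $a$ be a product of $m$ elements of $A$. Then $|ay|_{m+1}\le|y|_1$. So multiplication by $a$ gives a map $\Lambda_0\to Z/\Lambda_1$ of norm at most $1$. Its image has determinant at most $1$, and is therefore zero. Thus $a\Lambda_0\subset\Lambda_1$.

These products $a$ span $k$, so $\Lambda_1$ has full rank and equals $Z$. Its determinant is $|\operatorname{disc}Z|^{1/2}H^{-m-1}$. Hence $|\operatorname{disc}Z|\le H^{2m+2}$. ∎

## 4. One point controls the covolume

**Proposition 4.1.** *Let $\Gamma<G$ be an irreducible arithmetic lattice. If $(*)$ holds for some $x\in X$ and $T\ge1$, then $d\le CT$ and $V/\iota(\Gamma)\le e^{CT}$.*

This is a form of strong approximation for Zariski dense subgroups [We] that is quantitative and uniform in the field. Its proof occupies the rest of the section.

Put $\mathfrak g=\operatorname{Lie}\mathbf G$, $n=\dim_k\mathfrak g$, $N=n^2$ and $\mathcal M=\operatorname{End}_k\mathfrak g$. The root system of $\mathbf G$, and hence $n$, is determined by $G$. We view $\Gamma$ inside $\mathcal M$ and fix a $\Gamma$-invariant $\mathcal O_k$-lattice $L\subset\mathfrak g$. A finite place $v$ has prime ideal $\mathfrak p_v$, completed local ring $\mathcal O_v$, and residue field $\mathbb F_v$ of order $q_v$ and characteristic $p_v$.

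### Step 1. The degree

For an embedding $\sigma:k\to\mathbb C$ let $\mathfrak g_\sigma=\mathfrak g\otimes_\sigma\mathbb C$. Call $\sigma$ *compact* if $\mathbf G$ is compact at the corresponding place. Then $\operatorname{Lie}G\otimes\mathbb C$ is the direct sum of the $\mathfrak g_\sigma$ with $\sigma$ noncompact. In particular there are at most $\dim G$ noncompact embeddings.

Let $\Gamma_0=\langle\Gamma_x(T)\rangle$. By fullness, $\Gamma_0$ and $G$ have the same invariant subspaces and intertwining maps in $\operatorname{Lie}G$ and its complexification. This has two consequences.

- **(F1)** The $\mathfrak g_\sigma$ with $\sigma$ noncompact are irreducible and pairwise non-isomorphic $\Gamma_0$-modules.
- **(F2)** The group $\Gamma_0$ is unbounded in each simple factor of $G$. Otherwise it would preserve the Lie algebra of a maximal compact subgroup of that factor.

The Zariski closure of $\Gamma_0$ in $\mathbf G$ has nonzero Lie algebra by (F2). By (F1) this Lie algebra is $\mathfrak g$. So $\Gamma_0$ is not virtually solvable.

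Norm $\mathfrak g_\sigma$ using the Cartan involution at $x$ if $\sigma$ is noncompact, and the Killing form if $\sigma$ is compact. For $\gamma\in\Gamma_x(t)$ the operator norms satisfy
$$\|\gamma\|_\sigma\le e^t\ \ (\sigma\text{ noncompact}),\qquad \|\gamma\|_\sigma=1\ \ (\sigma\text{ compact}).\tag{2}$$

Breuillard's height gap theorem [Br] says that a finite set $F\subset \mathrm{GL}_n(k)$ generating a group that is not virtually solvable satisfies
$$\frac1d\sum_v[k_v:\mathbb Q_v]\log^+R_v(F)\ge c(n)>0.$$
Here $R_v(F)$ is the joint spectral radius of $F$ at $v$. For $F=\Gamma_x(T)$, the finite places contribute nothing because $F$ preserves $L$. So (2) gives $d\le CT$. This is the argument behind the arithmetic Margulis lemma of [FHR1].

Condition $(*)$ persists when $T$ is increased. Multiplying $T$ by a constant, we may assume that $T\ge C_1d$, where $C_1=C_1(G)$ is as large as we need.

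Call $a\in\mathcal O_k$ *small* if $|\sigma a|\le e^{CT}$ for noncompact $\sigma$ and $|\sigma a|\le C$ for compact $\sigma$. A small integer satisfies $|\mathrm{Nm}_{k/\mathbb Q}\,a|\le e^{CT}$. By (2), a fixed integer polynomial in traces of elements of $\Gamma_x(CT)$ is small.

### Step 2. The centre of the ring generated by $\Gamma$

Let $\mathcal A$ be the $\mathbb Z$-span of $\Gamma$ in $\mathcal M$, and let $Z=\mathcal A\cap k\subset\mathcal O_k$. We show that $Z$ is an order in $k$ and that
$$|\operatorname{disc}Z|=[\mathcal O_k:Z]^2\,|\operatorname{disc}k|\le e^{CT}.\tag{3}$$

By (F1) and Burnside's theorem, $\Gamma_x(T)$ generates $\mathcal M$ as a $k$-algebra. So $\Gamma_x(NT)$ contains a $k$-basis $b_1,\dots,b_N$ of $\mathcal M$.

There is a multilinear noncommutative polynomial over $\mathbb Z$ whose values on $n\times n$ matrices in characteristic zero are scalar and not all zero [Fo]. Substitute suitable $b_i$ for all but one of its variables. This gives a nonzero $k$-linear map $\lambda:\mathcal M\to k$ with $\lambda(\mathcal A)\subset Z$. The map
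$$\Theta:\mathcal M\to k^{N^2},\qquad \Theta(y)=\big(\lambda(b_iyb_j)\big)_{i,j}$$
is injective, because its kernel is a proper two-sided ideal.

Let $A\subset Z$ be the set of coordinates of the vectors $\Theta(\gamma)$ with $\gamma\in\Gamma_x((N+1)T)$. Its elements are small by (2), and $|A|\ge e^{\eta T/N^2}$ by $(*)$.

We check that the field $k'=\mathbb Q(A)$ equals $k$. For $\gamma\in\Gamma_x(T)$, the vectors $\Theta(b_l)$ and $\Theta(\gamma b_l)$ have coordinates in $k'$. So $\sum_lk'b_l$ is stable under left multiplication by $\Gamma_0$. Left multiplication by $\gamma$ has trace $n\operatorname{tr}\gamma$. Hence all elements of $\Gamma_0$ have trace in $k'$.

If $k'\ne k$, a noncompact embedding $\sigma$ agrees on $k'$ with some $\sigma'\ne\sigma$. The irreducible $\Gamma_0$-modules $\mathfrak g_\sigma$ and $\mathfrak g_{\sigma'}$ then have the same character, so they are isomorphic. This contradicts (F1) if $\sigma'$ is noncompact, and (F2) if $\sigma'$ is compact.

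For $C_1$ large, Proposition 3.2 now applies with $H\le e^{CT}$ and with $\epsilon$ depending only on $G$. Since $\mathbb Z[A]\subset Z$, this proves (3).

### Step 3. Integral models and exceptional places

A bounded subgroup of a semisimple group over a local field lies in a hyperspecial subgroup after a finite extension of the field [Se, Proposition 8]. (It fixes the barycentre of a facet of the building of the split group, and this point becomes a hyperspecial vertex after a ramified extension.)

So for each finite $v$ there is a finite extension of $k_v$, with ring of integers $\mathcal R_v$, and a split adjoint Chevalley model $\mathcal H_v$ of $\mathbf G$ over $\mathcal R_v$, such that $\Gamma\subset\mathcal H_v(\mathcal R_v)$. Put $\mathfrak h_v=\operatorname{Lie}\mathcal H_v$. On a basis defined over $\mathbb Z$, its Killing form has determinant $D_0$, a nonzero integer depending only on the root system.

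The integer $\Delta_1=\det(\operatorname{tr}b_ib_j)$ is nonzero and small. By Cramer's rule,
$$\Delta_1\operatorname{End}(\mathfrak h_v)\subset\sum_i\mathcal R_vb_i.\tag{4}$$

We use the following consequence of the theorem of Larsen and Pink.

> **(LP)** There is $J$, depending only on the root system, with the following property. Let $\mathcal H$ be the adjoint group of this type over $\overline{\mathbb F}_p$, with $p>3$. Let $F$ be a finite subgroup of order greater than $J$ that acts irreducibly on $\operatorname{Lie}\mathcal H$. Then, for some form of $\mathcal H$ over a finite field $\mathbb F_{q'}$, the group $F$ lies between $\mathcal H(\mathbb F_{q'})$ and its derived subgroup.

Indeed, by [LP, Theorem 0.5] the conclusion holds unless $F$ stabilizes a subspace, not invariant under $\mathcal H$, of a fixed representation defined over $\mathbb Z$. The reduced stabilizer of such a subspace is a proper subgroup with boundedly many components. Its Lie algebra is $F$-invariant, hence zero, so $|F|$ is bounded in that case.

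Choose $J+1$ distinct elements of $\Gamma_x(T)$. For each pair $\gamma\neq\gamma'$ among them, choose $l$ with $\operatorname{tr}((\gamma-\gamma')b_l)\ne0$. The product $\Delta_2$ of these traces is nonzero and small.

For a finite set $\Sigma$ of finite places put
$$\|\Sigma\|=\prod_{v\in\Sigma}|\mathcal O_v/p_v\mathcal O_v|.$$
Let $\mathfrak m$ be a maximal ideal of $Z$ with residue characteristic $p$, and let $Z_{\mathfrak m}$ be the completion. Call $\mathfrak m$ *unramified* if $Z_{\mathfrak m}/pZ_{\mathfrak m}$ is a field. In that case $Z_{\mathfrak m}$ is a discrete valuation ring with uniformizer $p$. So exactly one place $v$ lies above $\mathfrak m$, this place is unramified, and $Z_{\mathfrak m}=\mathcal O_v$.

Otherwise we call $\mathfrak m$ *ramified*. The nilradical of $Z_{\mathfrak m}/pZ_{\mathfrak m}$ then has at least half the total $\mathbb F_p$-dimension, and it lies in the kernel of the trace form. So the discriminant of $Z_{\mathfrak m}$ has $p$-adic valuation at least $\frac12\operatorname{rank}_{\mathbb Z_p}Z_{\mathfrak m}$.

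Fix a large constant $p_0=p_0(G)$. Let $\Sigma_0$ consist of the places that lie above a ramified $\mathfrak m$, or divide $\Delta_1\Delta_2$, or have $p_v\le p_0$. By (3),
$$\|\Sigma_0\|\le|\operatorname{disc}Z|^2\cdot|\mathrm{Nm}(\Delta_1\Delta_2)|\cdot C^d\le e^{CT}.$$

### Step 4. The remaining places

For every finite place $w$, let $\rho_w$ be the action of $\Gamma$ on $L/\mathfrak p_wL$, and let $\Gamma(w)$ be its kernel. Let $v\notin\Sigma_0$, and write $p=p_v$ and $q=q_v$.

By (4), the $b_i$ span $\operatorname{End}(\mathfrak h_v)$. So the invariant lattice $L\otimes\mathcal R_v$ equals $a\mathfrak h_v$ for some scalar $a$. The structure constants of the bracket on $L\otimes\mathcal O_v$ generate $a\mathcal R_v$, so we may take $a\in k_v$. Thus $L_v=a^{-1}L\otimes\mathcal O_v$ is an $\mathcal O_v$-form of $\mathfrak h_v$.

The schematic closure $\mathcal G_v$ of $\mathbf G$ in $\mathrm{GL}(L_v)$ becomes $\mathcal H_v$ over $\mathcal R_v$. It is therefore an adjoint semisimple group scheme with Lie algebra $L_v$. Let $\tilde{\mathcal G}_v$ be its simply connected cover. The covering map is finite, so the projection of $\mathcal K$ at $v$ lies in $\tilde{\mathcal G}_v(\mathcal O_v)$.

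The map $\rho_v$ is the reduction $\Gamma\to\mathcal G_v(\mathbb F_v)$. Let $S_v$ be the derived subgroup of $\mathcal G_v(\mathbb F_v)$. As $p$ is large, $S_v$ is nonabelian simple, is generated by elements of $p$-power order, and has trivial centralizer in $\mathcal G_v(\mathbb F_v)$. The group $\tilde{\mathcal G}_v(\mathbb F_v)$ is a perfect central extension of $S_v$.

**Claim 1.** *We have $\rho_v(\Gamma)\supset S_v$.*

The ring $Z$ surjects onto $\mathbb F_v$, and $v\nmid\Delta_1$. So the $\mathbb F_p$-span of $\rho_v(\Gamma)$ is all of $M_n(\mathbb F_v)$. Since $v\nmid\Delta_2$, we have $|\rho_v(\Gamma)|>J$. Thus (LP) applies.

The same $\mathbb F_p$-span lies in a conjugate of $M_n(\mathbb F_{q'})$, so $q'\ge q$. Hence $|\rho_v(\Gamma)|\ge cq^n$, and $\rho_v(\Gamma)$ has index at most $C$ in $\mathcal G_v(\mathbb F_v)$. Taking $p_0>C$, every element of $p$-power order acts trivially on the cosets. This proves Claim 1.

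It follows that the image under $\rho_v$ of a normal subgroup of $\Gamma$ is either trivial or contains $S_v$. In the second case we say that the subgroup *covers* $v$. Since $S_v$ is perfect, the normal subgroups covering $v$ are closed under taking commutator subgroups, and hence under finite intersections.

**Claim 2.** *If $v,w\notin\Sigma_0$ are distinct, then $\Gamma(w)$ covers $v$.*

Suppose not. Then $\rho_v$ factors through $\rho_w(\Gamma)$. Every proper quotient of $\rho_w(\Gamma)$ is abelian, so we obtain an isomorphism $\rho_w(\Gamma)\to\rho_v(\Gamma)$. It takes $S_w$ to $S_v$.

In large characteristic, every isomorphism $S_w\to S_v$ is induced by a field isomorphism $\mathbb F_w\to\mathbb F_v$ and an isomorphism of the algebraic groups over it [GLS, Theorems 2.2.10 and 2.5.1]. Since $S_v$ has trivial centralizer, the same map induces our isomorphism on all of $\rho_w(\Gamma)$. Its differential is an additive $\Gamma$-equivariant bijection $L/\mathfrak p_wL\to L/\mathfrak p_vL$.

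These two $\mathcal A$-modules therefore have the same annihilator in $Z$. So $v$ and $w$ lie above the same unramified maximal ideal, which is impossible. This proves Claim 2.

Now let $w\in\Sigma_0$, and suppose that $\Gamma(w)$ covers none of the distinct places $v_1,\dots,v_m\notin\Sigma_0$. Then $\Gamma(w)\subset\bigcap_i\Gamma(v_i)$. By Claim 2, $\bigcap_{j\ne i}\Gamma(v_j)$ covers $v_i$. Hence
$$\prod_iq_{v_i}\le\prod_i|S_{v_i}|\le[\Gamma:\Gamma(w)]\le q_w^N.$$
Let $\Sigma$ be obtained from $\Sigma_0$ by adding all such places, for all $w\in\Sigma_0$. Then
$$\|\Sigma\|\le\|\Sigma_0\|^{N+1}\le e^{CT}.\tag{5}$$
If $v\notin\Sigma$, then $\Gamma(w)$ covers $v$ for every finite $w\ne v$.

**Claim 3.** *If $v\notin\Sigma$, then $\mathcal K$ contains $\tilde{\mathcal G}_v(\mathcal O_v)$, embedded at the single place $v$.*

The $j$-th derived subgroup of $\Gamma(w)$ acts trivially on $L/\mathfrak p_w^{2^j}L$. Any finite intersection of such subgroups with $w\ne v$ covers $v$. By compactness, each element of $S_v$ therefore lifts to an element of the closure of $\Gamma$ in $\prod_{w\nmid\infty}\mathbf G(k_w)$ that is trivial away from $v$.

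The commutator map lifts to a $k$-morphism $\mathbf G\times\mathbf G\to\tilde{\mathbf G}$, which sends $\Gamma\times\Gamma$ into $\tilde\Gamma$. By continuity, $\mathcal K_v=\mathcal K\cap\tilde{\mathbf G}(k_v)$ maps onto $S_v$. It therefore maps onto $\tilde{\mathcal G}_v(\mathbb F_v)$.

The successive congruence quotients of $\tilde{\mathcal G}_v(\mathcal O_v)$ are copies of $L_v/pL_v$, which is an irreducible $\mathbb F_p[\Gamma]$-module. Lift a nontrivial unipotent element of $\tilde{\mathcal G}_v(\mathbb F_v)$ to $h\in\mathcal K_v$. Write its action on $L_v$ as $1+B$, where $B$ is nonzero and nilpotent modulo $p$. Since $p\ge2n$, we have $B^p\equiv0\pmod{p^2}$. So for some $f\in\mathbb Z[t]$,
$$(1+B)^p\equiv1+pB\big(1+Bf(B)\big)\not\equiv1\pmod{p^2}.$$
Thus $h^p$ has nonzero image in the first congruence quotient.

Since $\Gamma$ normalizes $\mathcal K_v$, irreducibility shows that $\mathcal K_v$ fills this quotient. Taking $p$-th powers shows that it fills all the later ones. As $\mathcal K_v$ is closed, Claim 3 follows.

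Writing $\mathcal K_\Sigma$ for the projection of $\mathcal K$ to the places in $\Sigma$, we conclude that
$$\mathcal K=\mathcal K_\Sigma\times\prod_{v\notin\Sigma}\tilde{\mathcal G}_v(\mathcal O_v).\tag{6}$$

### Step 5. The measure of $\mathcal K$

Give $k_v$ its standard measure: $\mathcal O_v$ has mass one, $\mathbb R$ has Lebesgue measure, and $\mathbb C$ has twice Lebesgue measure. Let $|\cdot|_v$ be the module of $k_v$, and let $\kappa$ be the Killing form. For a basis $(e_i)$ of $\mathfrak g\otimes k_v$, multiply the coordinate measure by $|\det\kappa(e_i,e_j)|_v^{1/2}$. The result $\mu_v$ does not depend on the basis. It determines Haar measures on $\mathbf G(k_v)$ and $\tilde{\mathbf G}(k_v)$, which we also call $\mu_v$. Write $\mu_\Sigma$, $\mu_f$ and $\mu_\infty$ for the products over $\Sigma$, the finite places and the infinite places.

For $v\notin\Sigma$, the Killing form is unimodular on $L_v$ and $\tilde{\mathcal G}_v\to\mathcal G_v$ is étale. The order formula for finite semisimple groups then gives
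$$\prod_{v\notin\Sigma}\mu_v\big(\tilde{\mathcal G}_v(\mathcal O_v)\big)=\prod_{v\notin\Sigma}\frac{|\tilde{\mathcal G}_v(\mathbb F_v)|}{q_v^{n}}\ge\zeta_k(2)^{-n}\ge\zeta(2)^{-nd}.\tag{7}$$

We now treat the places in $\Sigma$. For each rational prime $p$ below $\Sigma$, let $\mathcal A_p$ be the $\mathbb Z_p$-span of $\Gamma$ in $\prod_{v\in\Sigma,\,v\mid p}\mathcal M\otimes k_v$. By (5),
$$\prod_p|\mathcal A_p/p^2\mathcal A_p|\le\|\Sigma\|^{2N}\le e^{CT}.$$
Use the growth condition in $(*)$ at a larger multiple of $T$. By the pigeonhole principle, some $\gamma_0\ne1$ in $\Gamma_x(CT)$ lies in $1+p^2\mathcal A_p$ for all these $p$.

Put $\gamma=\gamma_0^{\deg\theta}$. The groups $1+p^2\mathcal A_p$ are torsion-free and $\Sigma$ is nonempty, so $\gamma\ne1$. Since $\deg\theta$ kills $H^1(k,\ker\theta)$, the element $\gamma$ lies in the normal subgroup $\theta(\tilde\Gamma)$ of $\Gamma$. Choose $l$ such that
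$$\Delta_3=\operatorname{tr}\big((\gamma-1)b_l\big)\ne0.$$
This integer is small.

The element $\log\gamma\in p^2\mathcal A_p$ is a derivation. So it equals $\operatorname{ad}Y_p$ for some $Y_p=(Y_v)$ in $\prod_{v\in\Sigma,\,v\mid p}\mathfrak g\otimes k_v$, and each $Y_v$ is nonzero. Put $\mathfrak l_p=\mathcal A_pY_p$. This module is spanned over $\mathbb Z_p$ by the vectors $gY_p$ with $g\in\Gamma$, and
$$\operatorname{ad}(gY_p)=g(\log\gamma)g^{-1}\in p^2\mathcal A_p.$$
Therefore $[\mathfrak l_p,\mathfrak l_p]\subset p^2\mathfrak l_p$.

For a Lie lattice with this property, the Campbell–Hausdorff formula defines a uniform pro-$p$ group, and any $\mathbb Z_p$-basis generates it topologically [DDMS, Theorem 9.8]. Choose a basis among the vectors $gY_p$. It follows that $U_p=\exp(\operatorname{ad}\mathfrak l_p)$ is the closed group generated by the $\Gamma$-conjugates of $\gamma$.

A closed subgroup of a product of pro-$p$ groups for distinct primes is the product of its projections. So the conjugates of $\gamma$ topologically generate $\prod_pU_p$, and hence $\theta(\mathcal K_\Sigma)\supset\prod_pU_p$. The map $\theta$ preserves measure locally. The exponential is injective on $\mathfrak l_p$, and its Jacobian is a unit because $\operatorname{ad}\mathfrak l_p\subset p^2\mathcal A_p$. Thus
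$$\mu_\Sigma(\mathcal K_\Sigma)\ge\mu_\Sigma(\mathfrak l),\qquad\text{where }\mathfrak l=\prod_p\mathfrak l_p.$$

Put $\mathfrak l'_v=\sum_i\mathcal O_vb_iY_v$. The module $\mathfrak l$ is stable under the closure of $Z$ in $\prod_{v\in\Sigma}\mathcal O_v$, and this closure has index at most $[\mathcal O_k:Z]$. Hence
$$\mu_\Sigma(\mathfrak l)\ge[\mathcal O_k:Z]^{-N}\prod_{v\in\Sigma}\mu_v(\mathfrak l'_v).$$

Write $Y_v$ as a scalar $y$ times a primitive vector of $\mathfrak h_v$. By (4), $\mathfrak l'_v\otimes\mathcal R_v\supset\Delta_1y\,\mathfrak h_v$. We also have $\log\gamma\in y\operatorname{End}(\mathfrak h_v)$ and $\gamma-1\in(\log\gamma)\mathcal A_p$. So $\Delta_3\in y\mathcal R_v$, and
$$\mathfrak l'_v\otimes\mathcal R_v\supset\Delta_1\Delta_3\,\mathfrak h_v.$$
Comparing determinants of the Killing form gives $\mu_v(\mathfrak l'_v)\ge|D_0|_v^{1/2}|\Delta_1\Delta_3|_v^n$. By the product formula and (3),
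$$\mu_\Sigma(\mathcal K_\Sigma)\ge[\mathcal O_k:Z]^{-N}\,|D_0|^{-d/2}\,|\mathrm{Nm}(\Delta_1\Delta_3)|^{-n}\ge e^{-CT}.$$
Together with (6) and (7), this proves
$$\mu_f(\mathcal K)\ge e^{-CT}.\tag{8}$$

### Step 6. The covolume

By the product formula, $|\operatorname{disc}k|^{-n/2}\mu_\infty\times\mu_f$ is the Tamagawa measure. The Tamagawa number of $\tilde{\mathbf G}$ is one (see [Ko] and [PR, §5.3]). Strong approximation therefore gives
$$\mu_\infty\big(\Gamma^c\backslash\tilde{\mathbf G}(k\otimes\mathbb R)\big)=\frac{|\operatorname{disc}k|^{n/2}}{\mu_f(\mathcal K)}.$$
Each compact factor of $\tilde{\mathbf G}(k\otimes\mathbb R)$ has a volume that depends only on the root system. The product of the other factors is a cover of $G$ of bounded degree, with a fixed Haar measure. Since $\theta(\tilde\Gamma)\subset\Gamma$, estimates (3) and (8) give
$$\frac V{\iota(\Gamma)}\le\operatorname{vol}\big(\theta(\Gamma^c)\backslash X\big)\le C^d\,\frac{|\operatorname{disc}k|^{n/2}}{\mu_f(\mathcal K)}\le e^{CT}.$$
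This proves Proposition 4.1. ∎

## 5. Proofs of the theorems

**Proof of Theorem A.** Let
$$\varepsilon=\frac{\operatorname{vol}(M_{\le R})}{V}=\mathbb P\big(\Gamma_x(2R)\ne\{1\}\big),$$
and assume that $\varepsilon>0$. Corollary 2.3 and Proposition 4.1 give
$$e^dV/\iota(\Gamma)\le e^{CT}\le\big(e^{2R+1}/\varepsilon\big)^{C'},$$
where $C'$ depends only on $G$. Take $\delta=1/C'$. ∎

**Proof of Theorem B.** We first show that $\iota(\Gamma)\le C$. In case 1 this holds by definition.

In cases 2 and 3, $\Gamma$ is arithmetic by Margulis's theorem, and $\iota(\Gamma)$ is at most the order of the congruence kernel of $\tilde{\mathbf G}$. In these cases the kernel is known to be central, and the Margulis–Platonov description of the normal subgroups of $\tilde{\mathbf G}(k)$ holds. See [Ra] for centrality in the isotropic case, [PR, Chapter 9] for the anisotropic groups in case 3, and the survey [PrR2]. The computation of the metaplectic kernel [PrR1] then bounds its order by the number of roots of unity in $k$. This number is $2$ if $k$ has a real place. Otherwise all embeddings are noncompact, so $d\le\dim G$ and the number is again bounded.

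Theorem A now gives (1) with $\alpha=\beta=\delta/4$ for all $V\ge V_0(G)$. For $V\le1$, inequality (1) is trivial. Up to isometry, there are only finitely many irreducible arithmetic quotients with $1<V<V_0$ [Bo, BP]. For each of them $\operatorname{vol}(M_{\le r})\to0$ as $r\to0$. So decreasing $\beta$ covers these as well. ∎

**Proof of Theorem C.** (a) We first recall the standard fact that no conjugate of $\Gamma$ has a nontrivial element within distance $cd^{-2}$ of the identity, if $c$ is small.

The eigenvalues of such an element are algebraic integers of degree at most $nd$. They lie within $O(cd^{-2})$ of $1$ at the noncompact embeddings, and on the unit circle at the compact ones. So their logarithmic Mahler measures are $O(cd^{-2})$. By Dobrowolski's theorem [Do], a nonzero algebraic integer of degree $m$ that is not a root of unity has logarithmic Mahler measure $\gg m^{-2}$. Hence the eigenvalues are roots of unity, of order at most $2(nd)^2$. Being so close to $1$ at a noncompact embedding, they equal $1$. The element is then unipotent, hence trivial because $\Gamma$ is cocompact.

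By packing, it follows that $|\Gamma_x(R)|\le Cd^{2\dim G}e^{CR}$ for all $x$. The trace formula for a compact quotient gives
$$\nu_\Gamma(\widehat\phi)-\phi(1)=\frac1{\operatorname{vol}(\Gamma\backslash G)}\int_{\Gamma\backslash G}\sum_{\gamma\ne1}\phi(g^{-1}\gamma g)\,dg.$$
The integrand vanishes unless $g$ lies above $M_{\le R/2}$. By Theorem A, the right side has absolute value at most
$$Cd^{2\dim G}e^{-\delta d}\,e^{CR}\,V^{-\delta}\,\|\phi\|_\infty.$$
Since $d^{2\dim G}e^{-\delta d}$ is bounded, (a) follows.

(b) Let $\pi$ be non-tempered, so that it is not weakly contained in the regular representation. Then there is a self-adjoint $\psi\in C_c^\infty(G)$ such that $\|\pi(\psi)\|=1$ and convolution by $\psi$ on $L^2(G)$ has norm $\tau<1$. Let $\psi$ be supported in $B_{R_0}$, and put $\phi=\psi^{*2j}$ with $j\ge1$.

We have $\operatorname{tr}\pi(\phi)\ge1$, and $\operatorname{tr}\pi'(\phi)\ge0$ for every $\pi'\in\widehat G$. Also
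$$\|\phi\|_\infty=\phi(1)=\|\psi^{*j}\|_2^2\le\tau^{2j-2}\|\psi\|_2^2.$$
So (a) gives
$$m(\pi,\Gamma)/V\ll_\pi\tau^{2j}\big(1+e^{2CjR_0}V^{-\delta}\big).$$
Taking $j=\delta\log V/(2CR_0)+O(1)$ proves (b) for non-tempered $\pi$.

Now let $\pi$ be a discrete series representation, and let $\phi\in C_c^\infty(G)$ be a pseudo-coefficient of $\pi$ [CD]. It has trace $1$ on $\pi$, trace $0$ on all other tempered irreducible representations, and nonzero trace on only finitely many elements of $\widehat G$. In particular $\phi(1)=\nu^G(\{\pi\})$. Apply (a) to $\phi$, and bound the finitely many non-tempered terms by the case just proved.

(c) Matsushima's formula expresses $b_j(\Gamma)$ as the finite sum
$$\sum_\pi m(\pi,\Gamma)\dim H^j(\operatorname{Lie}G,K;\pi).$$
By [BW, Theorem III.5.1], every contributing $\pi$ is non-tempered if $|2j-\dim X|>\ell_0$. If $\ell_0=0$, every contributing tempered $\pi$ is in the discrete series. Apply (b) to each term. The main terms add up to $\beta_j^{(2)}(X)V$. ∎
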